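\documentclass[a4paper]{amsart}

\usepackage[a4paper,hmargin=3cm,vmargin=4cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\hh}{{\mathbb{H}}}
\newcommand{\sph}{{\mathbb{S}}}
\newcommand{\dd}{\mathcal{D}}
\newcommand{\Sg}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\varphi}
\newcommand{\escpr}[1]{\langle#1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

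\begin{document}

\title[Stable constant mean curvature surfaces in $\hh^2\times\rr$]
{Eigenvalue estimates and characterization results \\ for compact stable surfaces \\ of constant mean curvature in $\hh^2\times\rr$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Sg$ be a compact connected surface without boundary immersed in $\hh^2\times\rr$ with constant mean curvature $H$. We prove that either $\Sg$ is a rotational sphere, or the second eigenvalue of its Jacobi operator is at most $-\big(H-\frac{1}{4H}\big)^2<0$. As a consequence, the rotational spheres are the only compact immersed surfaces that are stable under volume-preserving variations, and the only ones of Morse index one. This establishes the Barbosa--do Carmo theorem in $\hh^2\times\rr$ in the whole range $H>1/2$. It was previously known for $H\geq 1/\sqrt{2}$ by work of Souam. The proof relies on a family of geometric functions obtained by regarding the normal directions of $\Sg$ as light rays in a Lorentzian space adapted to $H$.
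\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}
\label{sec:intro}

A compact surface immersed in a Riemannian $3$-manifold has constant mean curvature when it is a critical point of the area for volume-preserving variations. It is called \emph{stable} if the second derivative of the area is non-negative for all such variations. Barbosa and do Carmo~\cite{bdc} proved that the round spheres are the only compact stable surfaces in $\rr^3$. Together with Eschenburg~\cite{bdce}, they obtained the same conclusion in $\sph^3$ and $\hh^3$. These theorems assume nothing about the topology, and they allow self-intersections. Stability cannot be dropped from them, as the tori of Wente~\cite{wente} show.

In this paper we solve the corresponding problem in the product $\hh^2\times\rr$, where $\hh^2$ has curvature $-1$. We first recall what was known.

The mean curvature of a compact constant mean curvature surface in $\hh^2\times\rr$ satisfies $H>1/2$ for a suitable orientation. For each such value there is an embedded rotational sphere with mean curvature $H$. Hsiang and Hsiang~\cite{hh} showed that these spheres are the only compact embedded examples, so that they solve the isoperimetric problem. Abresch and Rosenberg~\cite{ar} found a holomorphic quadratic differential, and deduced that they are also the only immersed examples of genus zero. The stability problem was studied by Souam~\cite{souam}, who settled it in $\sph^2\times\rr$. In $\hh^2\times\rr$ he proved that all the rotational spheres are stable, and that a compact stable surface is one of them \emph{provided $H\geq 1/\sqrt{2}$}. He also bounded the genus of a compact stable surface by one for $1/\sqrt{3}<H<1/\sqrt{2}$, and by two for $H=1/\sqrt{3}$. To our knowledge the classification has remained open for $1/2<H<1/\sqrt{2}$, and no bound on the genus was available for $H$ close to $1/2$.

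The same question has been considered in the other homogeneous $3$-manifolds with a four-dimensional isometry group. Torralbo and Urbano~\cite{tu} answered it for a range of Berger spheres. Very recently, Espinar and Mira~\cite{em} have proved that the compact stable surfaces in the Heisenberg space are rotational spheres.

Our main results are in Section~\ref{sec:char}. In Theorem~\ref{th:gap} we prove that, if a compact connected surface of constant mean curvature $H$ in $\hh^2\times\rr$ is not a rotational sphere, then the second eigenvalue of its Jacobi operator satisfies
\[
\lambda_2\leq-\Big(H-\frac{1}{4H}\Big)^2.
\]
From here we deduce in Corollary~\ref{cor:bdc} that \emph{the rotational spheres are the only compact stable surfaces immersed in $\hh^2\times\rr$}, with no restriction on $H$. They are even the only compact constant mean curvature surfaces of Morse index one.

Our argument resembles a scheme that Hurtado, Palmer and Rosales~\cite[Sect.~4]{hpr} employed for submanifolds of weighted model spaces. They take functions whose level sets are the expected solutions, and check that a hypothesis on the mean curvature makes them subharmonic for a weighted Laplacian. A global property, in their case parabolicity, then confines the submanifold to a level set. Here the Jacobi operator $L$ replaces the weighted Laplacian, and the global property is a bound on its index. The main difficulty is to find the right functions. Like the angle function used in \cite{hpr}, ours depend on the unit normal.

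To construct them we immerse $\hh^2\times\rr$ isometrically into the null cone of $\rr^{4,2}$. The immersion \emph{depends on $H$}, and it is chosen so that the rotational spheres of mean curvature $H$ lie in null hyperplanes (Lemma~\ref{lem:spheres}). A point of a surface, together with its unit normal, determines a totally isotropic plane of $\rr^{4,2}$, that is, a light ray in the conformal compactification of Minkowski $4$-space. Our functions are the components of a bivector $F$ spanning this plane. In Theorem~\ref{th:LF} we compute $LF$, and find that it is a non-negative combination of $F$ and of two other light rays, each of which meets $F$. It follows that every negative definite plane of $\rr^{4,2}$ provides one positive subsolution of $L$, and eight test functions whose second variations have negative sum. We then minimize a weighted integral of the subsolution among all these planes. If the minimum is attained, the eight test functions are orthogonal to the weight. If it is not, a limit of subsolutions vanishes identically, and this forces the surface to be a sphere.

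Some ingredients are classical. The description of oriented tangent planes by isotropic planes of $\rr^{4,2}$ comes from Lie sphere geometry, see Cecil~\cite{cecil}. The balancing of test functions by a non-compact group is due to Hersch~\cite{hersch}. It was developed for the M\"obius group by Li and Yau~\cite{ly} and El Soufi and Ilias~\cite{ei}, and conformal flatness is also exploited in \cite{souam}. What is new here is the immersion adapted to $H$ and the formula for $LF$. They allow us to use the larger group $O(4,2)$, and to obtain a pointwise inequality that holds down to the critical value $H=1/2$.

The paper has three further sections. Section~\ref{sec:prelimi} contains background material, the immersion into the null cone, and an algebraic lemma. In Section~\ref{sec:functions} we introduce the geometric functions and establish their properties. In Section~\ref{sec:char} we prove the eigenvalue estimate and the classification of compact stable surfaces.

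\section{Preliminaries}
\label{sec:prelimi}

In this section we fix the notation and collect the elementary facts needed later.

\subsection{Constant mean curvature surfaces in $\hh^2\times\rr$}
\label{subsec:cmc}
\noindent

Let $\rr^{a,b}$ denote $\rr^{a+b}$ with a scalar product $\escpr{\cdot\,,\cdot}$ having $a$ positive and $b$ negative directions. We see $\hh^2$ as one sheet of $\{x\in\rr^{2,1}\,;\,\escpr{x,x}=-1\}$, and write $(x,t)$ for the points of $M:=\hh^2\times\rr$. We denote by $D$ the Levi-Civita connection of $M$, and by $\xi$ the gradient of $t$. This is a parallel unit vector field. The Ricci tensor of $M$ is $\ric(X,Y)=-\escpr{X,Y}+\escpr{X,\xi}\escpr{Y,\xi}$.

Let $\Sg$ be a surface with empty boundary immersed in $M$, with a unit normal $N$. The shape operator is $AX:=-D_XN$, and the mean curvature is $H:=(\tr A)/2$. We say that $\Sg$ is an \emph{$H$-surface} if $H$ is constant. We decompose
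\[
\xi=T+\nu N,
\]
where $T$ is tangent to $\Sg$ and $\nu$ is the \emph{angle function}, so that $|T|^2+\nu^2=1$. The symbols $\nabla$, $\divv$ and $\Delta$ refer to the induced metric. On an $H$-surface we have
\begin{equation}
\label{eq:structure}
\nabla_XT=\nu AX,\qquad \nabla\nu=-AT,\qquad \divv T=2H\nu,\qquad \divv A=-\nu T.
\end{equation}
The first three equalities follow from $D\xi=0$. The last one is the contracted Codazzi equation $\escpr{\divv A,X}=2X(H)-\ric(X,N)$.

Suppose that $\Sg$ is a compact $H$-surface. Take a point of $\Sg$ at maximal distance $r$ from a given vertical line. Comparison with the vertical cylinder of radius $r$ gives $2|H|\geq\coth r>1$. Hence we may, and always will, orient compact $H$-surfaces so that $H>1/2$.

The \emph{Jacobi operator} and the \emph{index form} of $\Sg$ are
\begin{equation}
\label{eq:jacobi}
L:=\Delta+|A|^2+\ric(N,N)=\Delta+|A|^2-|T|^2,\qquad Q(u,u):=-\int_\Sg u\,Lu\,da.
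\end{equation}
The surface is \emph{stable} if $Q(u,u)\geq 0$ for any $u\in C^\infty(\Sg)$ with $\int_\Sg u\,da=0$, see \cite{bdce}. We denote by $\lambda_1\leq\lambda_2\leq\cdots$ the eigenvalues of $L$, with the convention $Lu+\lambda u=0$. The \emph{Morse index} is the number of negative eigenvalues. Any two-dimensional space of functions contains a non-trivial function of mean zero, so that a stable surface satisfies $\lambda_2\geq 0$.

\subsection{An isometric immersion into a null cone}
\label{subsec:cone}
\noindent

Fix $H>0$ and put
\[
k:=\frac{1}{2H}.
\]
Write $\rr^{4,2}=\rr^{2,1}\oplus\rr^{2,1}$, with $\hh^2$ contained in the first summand. In the second summand we take a solution $(\gamma,\eps,\beta)$ of the linear system
\begin{equation}
\label{eq:frame}
\gamma'=\eps,\qquad \eps'=-\gamma-k\beta,\qquad \beta'=-k\eps,
\end{equation}
whose initial value is an orthogonal basis with $\escpr{\gamma,\gamma}=\escpr{\eps,\eps}=1$ and $\escpr{\beta,\beta}=-1$. The system preserves all the scalar products, so that these relations hold for any $t\in\rr$. We define
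\[
p:M\to\rr^{4,2},\qquad p(x,t):=x+\gamma(t).
\]
The differential of $p$ is the identity on $T_x\hh^2$, and it sends $\xi$ to $\eps$. Thus $p$ is an isometric immersion. From now on we identify the tangent vectors of $M$ with their images in $\rr^{4,2}$, and we regard $x$, $p$ and $\beta$ as maps from $M$ to $\rr^{4,2}$. These three maps are orthogonal to $TM$, and
\begin{equation}
\label{eq:products}
\escpr{p,p}=\escpr{p,\beta}=\escpr{x,\beta}=0,\qquad \escpr{x,x}=\escpr{x,p}=\escpr{\beta,\beta}=-1.
\end{equation}

Let $\ptl_X$ be the usual derivative of a vector-valued map in the direction $X$. For vector fields $X,Y$ on $\hh^2$ one has $\ptl_XY=D_XY+\escpr{X,Y}\,x$. By combining this with \eqref{eq:frame} we get, for vector fields $X,Y$ on $M$,
\begin{equation}
\label{eq:gauss}
\begin{split}
\ptl_XY&=D_XY+\escpr{X,Y}\,x-\escpr{X,\xi}\escpr{Y,\xi}\,(p+k\beta),
\\
\ptl_Xp&=X,\qquad \ptl_X\beta=-k\,\escpr{X,\xi}\,\xi.
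\end{split}
\end{equation}

\subsection{Bivectors in $\rr^{4,2}$}
\label{subsec:bivectors}
\noindent

In $\Lambda^2\rr^{4,2}$ we use the scalar product determined by
\[
\escpr{u\wedge v,z\wedge w}:=\escpr{u,z}\escpr{v,w}-\escpr{u,w}\escpr{v,z}.
\]
A non-zero decomposable bivector $u\wedge v$ determines the plane spanned by $u$ and $v$, and this plane depends continuously on the bivector. We define
\[
\dd:=\{e_5\wedge e_6\,;\,\escpr{e_5,e_5}=\escpr{e_6,e_6}=-1,\ \escpr{e_5,e_6}=0\}.
\]
Equivalently, $\dd$ consists of the decomposable bivectors $E$ with $\escpr{E,E}=1$ whose plane is negative semidefinite. In particular, $\dd$ is closed in $\Lambda^2\rr^{4,2}$.

Given $E=e_5\wedge e_6\in\dd$, choose an orthonormal basis $\{e_1,\ldots,e_4\}$ of the positive definite space $\{e_5,e_6\}^\bot$. For bivectors $\zeta$ and $\eta$ we set
\begin{equation}
\label{eq:mixed}
\zeta_{ia}:=\escpr{\zeta,e_i\wedge e_a},\qquad [\zeta,\eta]_E:=\sum_{i=1}^4\sum_{a=5}^6\zeta_{ia}\,\eta_{ia}.
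\end{equation}
The next lemma is the source of all the inequalities in the paper.

\begin{lemma}
\label{lem:algebra}
Let $u,v,w\in\rr^{4,2}$ be null vectors such that $u\neq 0$, $\escpr{u,v}=\escpr{u,w}=0$ and $\escpr{v,w}<0$. Then, for any $E\in\dd$, we have:
\begin{itemize}
\item[(i)] $\escpr{u\wedge v,E}\,\escpr{u\wedge w,E}>0$,
\item[(ii)] $[u\wedge v,u\wedge w]_E\geq 0$,
\item[(iii)] $[u\wedge v,u\wedge v]_E=2\,\escpr{u\wedge v,E}^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $z\in\rr^{4,2}$ let $z_+\in\rr^4$ have coordinates $\escpr{z,e_i}$, $1\leq i\leq 4$, and let $z_-\in\rr^2$ have coordinates $\escpr{z,e_5}$, $\escpr{z,e_6}$. Then $\escpr{z,z'}=z_+\cdot z'_+-z_-\cdot z'_-$, where the dot is the Euclidean product. As $u$ is null and non-zero, $|u_+|=|u_-|=:\rho>0$.

Adding multiples of $u$ to $v$ and $w$ changes neither the hypotheses nor the bivectors in the statement. So we can assume that $u_-\cdot v_-=u_-\cdot w_-=0$, and then also $u_+\cdot v_+=u_+\cdot w_+=0$. Let $j\in\rr^2$ be the unit vector with $\det(u_-,j)=\rho$. We have $v_-=c\,j$ and $w_-=d\,j$ for some $c,d\in\rr$. Since $v$ and $w$ are null, $|v_+|=|c|$ and $|w_+|=|d|$. Therefore
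\[
0>\escpr{v,w}=v_+\cdot w_+-cd\geq-|cd|-cd,
\]
which forces $cd>0$. This proves (i), because $\escpr{u\wedge v,E}=\det(u_-,v_-)=\rho c$ and $\escpr{u\wedge w,E}=\rho d$.

The matrix with entries $(u\wedge v)_{ia}$ is $u_+\otimes v_--v_+\otimes u_-$, and similarly for $u\wedge w$. By the orthogonality relations above,
\[
[u\wedge v,u\wedge w]_E=\rho^2\,(cd+v_+\cdot w_+)\geq 0,\qquad [u\wedge v,u\wedge v]_E=2\rho^2c^2.
\]
This gives (ii) and (iii).
\end{proof}

\section{Geometric functions on constant mean curvature surfaces}
\label{sec:functions}

Throughout this section $\Sg$ is an $H$-surface in $M$ with $H>0$, and $p$ is the immersion of Section~\ref{subsec:cone} for the same value of $H$. On $\Sg$ we consider the symmetric tensor $B$, half of its trace $b$, and its traceless part $B_0$, given by
\[
BX:=AX+k\,\escpr{X,T}\,T,\qquad b:=H+\frac{|T|^2}{4H},\qquad B_0:=B-b\,\text{Id}.
\]
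Up to a constant factor, $B_0$ is the real part of the Abresch--Rosenberg differential~\cite{ar}. We will use the identities
\begin{equation}
\label{eq:b}
2b=2H+k\,|T|^2,\qquad 2bk=1+k^2\,|T|^2,\qquad b^2-|T|^2=\Big(H-\frac{|T|^2}{4H}\Big)^2.
\end{equation}
We also define the following maps from $\Sg$ to $\rr^{4,2}$:
\[
\ell:=\beta+N,\qquad \ell^*:=\beta-N,\qquad s:=\ell+b\,p.
\]
By \eqref{eq:products} they are non-zero null vectors orthogonal to $p$. Our main object is the bivector
\[
F:=p\wedge\ell=p\wedge s.
\]
From \eqref{eq:gauss} and the equality $\xi=T+\nu N$ we obtain, for any $X$ tangent to $\Sg$,
\begin{align}
\label{eq:dl}
\ptl_X\ell&=-BX-\nu\,\escpr{X,T}\,(p+k\ell),
\\
\label{eq:dF}
\ptl_XF&=X\wedge\ell-p\wedge BX-k\nu\,\escpr{X,T}\,F.
\end{align}

We begin by locating the rotational spheres in this picture. The next statement is contained in the classification by Abresch and Rosenberg~\cite{ar} of the surfaces with $B_0=0$. We include a short proof, since it explains the choice of $k$.

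\begin{lemma}
\label{lem:spheres}
If $\Sg$ is compact and connected, and $B_0=0$ on $\Sg$, then $\Sg$ is an embedded rotational sphere.
\end{lemma}

\begin{proof}
We have $AT=(b-k|T|^2)\,T$. Hence \eqref{eq:structure} gives $X(b)=k\nu\,(b-k|T|^2)\escpr{X,T}$. By \eqref{eq:dl} and \eqref{eq:b} it follows that
\[
\ptl_Xs=-k\nu\,\escpr{X,T}\,s.
\]
So the line spanned by $s$ is constant on $\Sg$.

Take a point of $\Sg$ where $t$ is maximal, and let $(o,t_0)$ be its image in $M$. At this point $T=0$ and $2H\nu=\Delta t\leq 0$, so that $N=-\xi$. Thus $s$ takes there the value
\[
z:=\beta(t_0)-\eps(t_0)+H\,(o+\gamma(t_0)).
\]
As $\escpr{p,s}=0$, we get $\escpr{p,z}=0$ on $\Sg$. This equation reads $H\cosh r=\psi(t)$, where $r$ is the distance from $x$ to $o$ in $\hh^2$ and $\psi(t):=\escpr{\gamma(t),z}$.

Recall that $k<1$, and put $\omega:=\sqrt{1-k^2}$. From \eqref{eq:frame} we have
\[
\psi'''=-\omega^2\psi',\qquad \psi(t_0)=H,\qquad \psi'(t_0)=-1,\qquad \psi''(t_0)=k-H.
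\]
Using that $2Hk=1$ we find $\psi(t)=H\omega^{-2}\big(k^2+\cos\omega(t-t_1)\big)$ for some $t_1\in\rr$. Hence the image of $\Sg$ lies in the set
\[
(1-k^2)\cosh r=k^2+\cos\omega(t-t_1).
\]
This set is a disjoint union of vertical translates of a smooth embedded rotational sphere. The immersion is then a covering map onto one of these spheres, and so a diffeomorphism.
\end{proof}

We now compute the Jacobi operator of $F$, acting componentwise. The formula involves the non-negative function
\begin{equation}
\label{eq:q}
q:=\frac12\,|B_0|^2+\Big(H-\frac{|T|^2}{4H}\Big)^2.
\end{equation}

\begin{theorem}
\label{th:LF}
On any $H$-surface with $H>0$ we have
\begin{equation}
\label{eq:LF}
LF=q\,F+\frac12\,|B_0|^2\;p\wedge\ell^*+m\wedge s,
\end{equation}
where $m:\Sg\to\rr^{4,2}$ is a smooth map such that $\escpr{m,m}=\escpr{m,s}=0$ and $\escpr{m,p}=-2$.
\end{theorem}

\begin{proof}
We work at a fixed point of $\Sg$, with a local orthonormal frame $\{X_1,X_2\}$ such that $\nabla X_i=0$ at that point. There $\Delta F=\sum_i\ptl_{X_i}\ptl_{X_i}F$. We differentiate separately the three terms in \eqref{eq:dF}. Note that $\sum_iX_i\wedge BX_i=0$, since $B$ is symmetric.

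For the first term, equation \eqref{eq:gauss} gives $\sum_i\ptl_{X_i}X_i=2HN+2x-|T|^2(p+k\beta)$. By \eqref{eq:dl}, \eqref{eq:b} and the equality $\beta\wedge\ell=-N\wedge\ell$, we get
\begin{equation}
\label{eq:term1}
\sum_i\ptl_{X_i}(X_i\wedge\ell)=(2x+2bN-k\nu T)\wedge\ell+\nu\,p\wedge T-|T|^2F.
\end{equation}

For the second term, we use \eqref{eq:structure} and $2Hk=1$ to obtain
\[
\divv B=-\nu T+k\,(2H\nu\,T+\nu AT)=k\nu\,AT.
\]
Moreover $\tr(AB)=|B|^2-k\escpr{BT,T}$. Hence \eqref{eq:gauss} yields
\begin{align*}
\sum_i\ptl_{X_i}(BX_i)&=\divv B+\tr(AB)\,N+2b\,x-\escpr{BT,T}\,(p+k\beta)
\\
&=k\nu\,AT+|B|^2N+2b\,x-\escpr{BT,T}\,(p+k\ell),
\end{align*}
and so
\begin{equation}
\label{eq:term2}
-\sum_i\ptl_{X_i}(p\wedge BX_i)=-p\wedge\big(k\nu\,AT+|B|^2N+2b\,x\big)+k\,\escpr{BT,T}\,F.
\end{equation}

The third term contributes $-k\divv(\nu T)\,F-k\nu\,\ptl_TF$. By \eqref{eq:structure} and \eqref{eq:dF} this equals
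\begin{equation}
\label{eq:term3}
-k\nu\,T\wedge\ell+k\nu\,p\wedge BT+\big(k\,\escpr{AT,T}-\nu^2+k^2\nu^2|T|^2\big)F.
\end{equation}

We now add \eqref{eq:term1}, \eqref{eq:term2} and \eqref{eq:term3}. Define
\[
y:=x+bN-k\nu\,T.
\]
The terms written in the form $(\cdots)\wedge\ell$ add up to $2y\wedge\ell$. Since $(B-A)T=k|T|^2T$ and $|B|^2=|B_0|^2+2b^2$, the terms written in the form $p\wedge(\cdots)$ add up, by \eqref{eq:b}, to
\[
p\wedge\big((1+k^2|T|^2)\,\nu T-|B|^2N-2b\,x\big)=-2b\,p\wedge y-|B_0|^2\,p\wedge N.
\]
For the multiples of $F$ we use that $k\escpr{(A+B)T,T}=|B|^2-|A|^2$ and $|T|^2+\nu^2=1$. Altogether,
\[
\Delta F=2y\wedge s-|B_0|^2\,p\wedge N+\big(|B|^2-|A|^2-1+k^2\nu^2|T|^2\big)F.
\]
On the other hand, \eqref{eq:products} shows that
\begin{equation}
\label{eq:y}
\escpr{y,y}=-1+b^2+k^2\nu^2|T|^2,\qquad \escpr{y,p}=-1,\qquad \escpr{y,s}=0.
\end{equation}
Taking \eqref{eq:jacobi} into account we arrive at
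\[
LF=2y\wedge s+\escpr{y,y}\,F+|B_0|^2\,(F-p\wedge N)+(b^2-|T|^2)\,F.
\]
Here $F=p\wedge s$ and $F-p\wedge N=p\wedge\beta=\frac12\,(F+p\wedge\ell^*)$. By \eqref{eq:b} this is \eqref{eq:LF} with
\[
m:=2y+\escpr{y,y}\,p.
\]
The stated properties of $m$ are immediate from \eqref{eq:y}.
\end{proof}

By combining this formula with Lemma~\ref{lem:algebra} we obtain the subsolutions and the pointwise inequality announced in the Introduction.

\begin{corollary}
\label{cor:signs}
Suppose that $\Sg$ is connected, and let $E\in\dd$. Then:
\begin{itemize}
\item[(i)] the functions $\escpr{F,E}$, $\escpr{p\wedge\ell^*,E}$ and $\escpr{m\wedge s,E}$ are either all positive on $\Sg$, or all negative on $\Sg$,
\item[(ii)] the positive function $f:=|\escpr{F,E}|$ satisfies $Lf>qf$,
\item[(iii)] $[F,F]_E>0$ and $[F,LF-qF]_E\geq 0$ on $\Sg$.
\end{itemize}
\end{corollary}

\begin{proof}
As $\escpr{\ell,\ell^*}=\escpr{p,m}=-2$, Lemma~\ref{lem:algebra} applies at any point of $\Sg$ to the triples $(u,v,w)=(p,\ell,\ell^*)$ and $(u,v,w)=(s,p,m)$. The pair $(u\wedge v,u\wedge w)$ equals $(F,p\wedge\ell^*)$ in the first case, and $(-F,-m\wedge s)$ in the second. So (i) follows from Lemma~\ref{lem:algebra}~(i) and the connectedness of $\Sg$. Statement (ii) comes from (i) and \eqref{eq:LF}. Statement (iii) comes from \eqref{eq:LF} and parts (ii) and (iii) of the lemma.
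\end{proof}

\section{Characterization results for compact surfaces}
\label{sec:char}

In this section we use the eight functions $F_{ia}$ of \eqref{eq:mixed} to estimate the spectrum of $L$. We first show that $E$ can be chosen so that all of them are orthogonal to a prescribed positive weight.

\subsection{A balancing result}
\label{subsec:balancing}
\noindent

The set $\dd$ is not compact, and a minimizing sequence in it may diverge. The next proposition shows that, for our functional, this can only happen when $B_0$ vanishes identically.

\begin{proposition}
\label{prop:balancing}
Let $\Sg$ be a compact connected $H$-surface on which $B_0$ does not vanish identically. Then, for any positive function $\var\in C^\infty(\Sg)$, there is $E\in\dd$ such that
\begin{equation}
\label{eq:balanced}
\int_\Sg F_{ia}\,\var\,da=0,\qquad 1\leq i\leq 4,\quad 5\leq a\leq 6.
\end{equation}
\end{proposition}

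\begin{proof}
Consider the function
\[
\Phi(E):=\int_\Sg|\escpr{F,E}|\,\var\,da,\qquad E\in\dd,
\]
and a minimizing sequence $\{E_n\}$. By Corollary~\ref{cor:signs}~(i), after changing $E_n$ to $-E_n$ if necessary, we have
\begin{equation}
\label{eq:positive}
\escpr{F,E_n}>0,\qquad \escpr{p\wedge\ell^*,E_n}>0,\qquad \escpr{m\wedge s,E_n}>0\qquad\text{on }\Sg.
\end{equation}

We claim that $\{E_n\}$ is bounded for an auxiliary norm $\|\cdot\|$ in $\Lambda^2\rr^{4,2}$. Otherwise, along a subsequence, $\|E_n\|\to\infty$ and $E_n/\|E_n\|$ converges to a non-zero decomposable bivector $Z$. The plane $\Pi$ of $Z$ is a limit of negative definite planes, so it is negative semidefinite. Since $\Phi(E_n)/\|E_n\|\to 0$, the function $\escpr{F,Z}$ vanishes identically on $\Sg$. We apply $L$ to this function. From \eqref{eq:LF} we get
\[
0=\frac12\,|B_0|^2\,\escpr{p\wedge\ell^*,Z}+\escpr{m\wedge s,Z},
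\]
and both summands are non-negative by \eqref{eq:positive}. Hence $\escpr{p\wedge\ell^*,Z}=0$ on the non-empty open set $U:=\{B_0\neq 0\}$. As $2\,p\wedge\beta=F+p\wedge\ell^*$, we deduce that
\[
\escpr{p\wedge\beta,Z}=0\qquad\text{on }U.
\]

Fix a point of $U$. The last equality says that the pairing between $\text{span}\{p,\beta\}$ and $\Pi$ is degenerate. So there is a non-zero vector $z=c_1p+c_2\beta$ orthogonal to $\Pi$. Since $\escpr{z,z}=-c_2^2\leq 0$, the subspace $\Pi+\rr z$ is negative semidefinite. Such a subspace of $\rr^{4,2}$ has dimension at most two, and therefore $z\in\Pi$. Then $z$ is orthogonal to itself, so that $c_2=0$ and $p\in\Pi$.

We have shown that $p(U)\subset\Pi$. By differentiating, $\Pi$ contains the tangent planes of $U$. This is impossible, since these planes are positive definite. The claim is proved.

As $\dd$ is closed, $\Phi$ attains its minimum at some $E=e_5\wedge e_6\in\dd$ with $\escpr{F,E}>0$ on $\Sg$. Near $E$ the absolute value in the definition of $\Phi$ can be omitted. For $1\leq i\leq 4$, the curves
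\[
\sigma\mapsto(\cosh\sigma\,e_5+\sinh\sigma\,e_i)\wedge e_6,\qquad \sigma\mapsto e_5\wedge(\cosh\sigma\,e_6+\sinh\sigma\,e_i)
\]
lie in $\dd$ and pass through $E$ at $\sigma=0$, with velocities $e_i\wedge e_6$ and $-e_i\wedge e_5$. The vanishing of the derivative of $\Phi$ along them is \eqref{eq:balanced}.
\end{proof}

\subsection{The second eigenvalue of the Jacobi operator}
\label{subsec:eigenvalue}
\noindent

We can now prove our main estimate.

\begin{theorem}
\label{th:gap}
Let $\Sg$ be a compact connected $H$-surface immersed in $\hh^2\times\rr$ which is not an embedded rotational sphere. Then there is a two-dimensional space $\mathcal{V}\subset C^\infty(\Sg)$ such that
\begin{equation}
\label{eq:twodim}
Q(u,u)\leq-\int_\Sg q\,u^2\,da,\qquad\text{for any }u\in\mathcal{V},
\end{equation}
where $q$ is the function in \eqref{eq:q}. In particular,
\begin{equation}
\label{eq:gap}
\lambda_2\leq-\Big(H-\frac{1}{4H}\Big)^2<0.
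\end{equation}
\end{theorem}

\begin{proof}
Let $\mu_1<\mu_2$ be the first two eigenvalues of the Schr\"odinger operator $L-q$, with the same sign convention as for $L$. Let $\var>0$ be an eigenfunction for $\mu_1$. By Lemma~\ref{lem:spheres} the tensor $B_0$ does not vanish identically. So Proposition~\ref{prop:balancing} provides $E\in\dd$ such that all the functions $F_{ia}$ are $L^2$-orthogonal to $\var$. By the variational characterization of $\mu_2$,
\[
\mu_2\int_\Sg F_{ia}^2\,da\leq-\int_\Sg F_{ia}\,(L-q)F_{ia}\,da.
\]
We sum over $i$ and $a$, and use Corollary~\ref{cor:signs}~(iii), to obtain
\[
\mu_2\int_\Sg[F,F]_E\,da\leq-\int_\Sg[F,LF-qF]_E\,da\leq 0.
\]
Since $[F,F]_E>0$ we get $\mu_2\leq 0$. Thus \eqref{eq:twodim} holds on the space $\mathcal{V}$ spanned by $\var$ and an eigenfunction for $\mu_2$.

Finally, as $|T|\leq 1$ and $H>1/2$, we have
\[
H-\frac{|T|^2}{4H}\geq H-\frac{1}{4H}>0.
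\]
Hence $q\geq\big(H-\frac{1}{4H}\big)^2$, and \eqref{eq:gap} follows from \eqref{eq:twodim} and the min-max principle.
\end{proof}

\begin{example}
Fix $H>1/2$ and put $\omega:=\sqrt{1-k^2}$. The solutions of \eqref{eq:frame} are periodic with period $2\pi/\omega$. Hence the proof of \eqref{eq:gap} also applies to compact connected $H$-surfaces with $B_0\not\equiv 0$ in the quotient of $M$ by the vertical translation of length $2\pi/\omega$. One such surface is the flat torus over a circle of curvature $2H$ in $\hh^2$. This circle has length $2\pi/\sqrt{4H^2-1}$, and $L=\Delta+4H^2-1$. Therefore
\[
\lambda_2=\omega^2-(4H^2-1)=-4\,\Big(H-\frac{1}{4H}\Big)^2.
\]
So, within this larger class of surfaces, \eqref{eq:gap} is optimal up to a factor of at most $4$ for every $H>1/2$.
\end{example}

\subsection{Stable surfaces}
\label{subsec:stable}
\noindent

We finish with the Barbosa--do Carmo theorem in $\hh^2\times\rr$.

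\begin{corollary}
\label{cor:bdc}
For a compact constant mean curvature surface $\Sg$ without boundary immersed in $\hh^2\times\rr$, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $\Sg$ is stable,
\item[(ii)] $\Sg$ has Morse index one,
\item[(iii)] $\Sg$ is an embedded rotational sphere.
\end{itemize}
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:signs}~(ii), each connected component of $\Sg$ carries a function $f$ with $Q(f,f)<0$. So the Morse index is at least the number of components. If $\Sg$ is stable then $\lambda_2\geq 0$, and the index is exactly one. If the index is one then $\Sg$ is connected and $\lambda_2\geq 0$, so that $\Sg$ is an embedded rotational sphere by Theorem~\ref{th:gap}. Finally, all the rotational constant mean curvature spheres in $\hh^2\times\rr$ are stable by a theorem of Souam~\cite{souam}.
\end{proof}

\begin{remark}
By scaling, Corollary~\ref{cor:bdc} holds in $\hh^2(\kappa)\times\rr$ for any curvature $\kappa<0$, and \eqref{eq:gap} becomes $\lambda_2\leq-\big(H+\frac{\kappa}{4H}\big)^2$. The product structure is used in an essential way in the definition of $p$. Our argument does not address the same problem in the universal cover of $\text{SL}_2(\rr)$.
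\end{remark}

\end{document}
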